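\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{cor}{Corollary} \newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem} \newtheorem{prop}{Proposition}
\newenvironment{proof}{\noindent {\sc Proof:}}{$\Box$ \vspace{2 ex}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\begin{center} {\large Riffle shuffles of decks with repeated cards:
cutoff and limit profile} \end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract} Bayer and Diaconis showed that $\frac{3}{2}\log_2 n$
riffle shuffles mix $n$ distinct cards. We find the corresponding
number, up to an additive constant, for every deck in which some cards
are identical. Suppose that there are $m \geq 2$ kinds of card, with
multiplicities $n_1 \geq \cdots \geq n_m$. From the worst starting
order there is a total variation cutoff, with bounded window, at
\[ \log_2 n+\tfrac{1}{2}\log_2\Big(\sqrt m+\sum_{u=2}^m n_u/n_{u-1}\Big)\]
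shuffles. For comparable multiplicities this is $\log_2 n+\frac12
\log_2 m+O(1)$. Well beyond $\log_2 n+\frac14\log_2 m$ shuffles, the
distance from each individual starting order is given asymptotically
by an explicit Gaussian formula. The proofs compare a shuffle with a
random walk on the circle. \end{abstract}

\section{Introduction}

The standard model of a riffle shuffle is that of Gilbert, Shannon and
Reeds. It is the case $a=2$ of the $a$-shuffle, in which $n$ cards are
cut multinomially into $a$ packets and the packets are interleaved
uniformly at random. An $a$-shuffle followed by a $b$-shuffle is an
$ab$-shuffle, so $t$ riffle shuffles make one $2^t$-shuffle. Sharpening
an estimate of Aldous \cite{A}, Bayer and Diaconis \cite{BD} proved
that if $a \sim cn^{3/2}$, then the total variation distance to uniform
tends to
\begin{equation} \label{bd}
2\Phi\Big(\frac{1}{4\sqrt3\,c}\Big)-1,
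\end{equation}
where $\Phi$ is the standard normal distribution function. Thus there
is a cutoff at $\frac32\log_2 n$ shuffles.

Our starting point is Problem 1 of Fulman's paper on the Brauer complex
\cite{F}. It asks about the Fourier transforms of affine shuffles at
representations of the Weyl group, with rates of convergence in
view. For ordinary riffle shuffles the eigenvalues were found by Hanlon
\cite{H}. They are powers of $1/a$, and since the chain is not
reversible they do not reveal the rate. The basic test case is the
representation of $S_n$ on the cosets of a Young subgroup. Here the
Fourier transform is the transition matrix for a deck with repeated
cards. This is also the case that arises at the card table, where suits
may be irrelevant or several packs may be combined.

Such decks have received a good deal of attention; see \cite{DF} for a
survey. Conger and Viswanath \cite{CV1},\cite{CV2} found transition
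probabilities for special decks, and proved that computing the relevant
descent polynomials is $\#P$-complete in general. Conger and Howald
\cite{CH} found the term of order $1/a$ in the transition probabilities
of a fixed deck. Assaf, Diaconis and Soundararajan \cite{ADS} analyzed
the position of a single card and the separation distance of a sorted
deck, for which about $\log_2 n$ shuffles are needed. Repeated cards
under random $k$-cycles are considered in \cite{Sh}. To our knowledge
the total variation mixing time of riffle shuffles with repeated cards
has remained open, even for a deck which is half red and half black.

The aim of this paper is to determine that mixing time for all
multiplicities at once. Theorem \ref{cutoff} locates the cutoff to
within a bounded number of shuffles. Theorem \ref{profile} extends
(\ref{bd}) to an arbitrary deck in an arbitrary starting order, once
$a$ is much larger than $nm^{1/4}$. The answer depends on the starting
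order only through the counts of adjacent pairs which appear in
\cite{CH}. For instance, in a large deck with four copies of each card,
one saves exactly one shuffle over the case of distinct cards if the
starting order is the worst one. One saves two if it is typical, and
three if it is sorted.

The key step is that an $a$-shuffle is dominated, up to a factor
$e^{2n/a}$, by a rotation invariant random walk on the circle. We
expand the density of this walk in clusters, as for a polymer model
\cite{KP}, and estimate a second moment by gluing two copies of the
expansion. Second moments of two independent shuffles were used by
Sellke \cite{Se} for biased shuffles of distinct cards. The way in
which a lognormal limit emerges is modeled on small subgraph
conditioning \cite{RW},\cite{J}.

The paper is laid out as follows. Section \ref{state} fixes notation
and states the results. Section \ref{circle} introduces the walk on the
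circle, and Section \ref{clusters} expands its density. Section
\ref{upper} proves the upper bound in Theorem \ref{cutoff}, Section
\ref{limit} proves Theorem \ref{profile}, and Section \ref{lower}
proves the lower bound. Section \ref{other} shows that a sorted deck
with few kinds of card mixes much faster than the worst one, and
records some problems which our methods do not settle.

\section{Decks with Repeated Cards} \label{state}

Fix multiplicities $\nu=(n_1,\cdots,n_m)$, where $m \geq 2$, $n_1 \geq
\cdots \geq n_m \geq 1$ and $\sum n_u=n$. A {\it deck} is a word
$D=d_1 \cdots d_n$ in which each {\it kind} $u \in \{1,\cdots,m\}$
occurs $n_u$ times. Let $\Delta(D,a)$ be the total variation distance
between the result of applying an $a$-shuffle to $D$ and a uniformly
random deck with multiplicities $\nu$. The uniform distribution is
stationary, so
\begin{equation} \label{mono}
\Delta(D,2a) \leq \Delta(D,a).
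\end{equation}
Put
\[ \lambda=\frac{n}{a}, \qquad R=\sum_{u=2}^m \frac{n_u}{n_{u-1}},
\qquad M=R+\sqrt m, \qquad t_\nu=\log_2 n+\tfrac12\log_2 M. \]
The letters $C$ and $c$ in inequalities denote positive absolute
constants, which may change from line to line.

\begin{theorem} \label{cutoff} The following hold for all
multiplicities $\nu$.
\begin{enumerate}
\item Every deck satisfies $\Delta(D,a) \leq Cn\sqrt M/a$. In
particular $\Delta(D,2^t) \leq C2^{t_\nu-t}$.
\item For each $\epsilon>0$ there is a number $c_\epsilon$, independent
of $\nu$, such that $\max_D \Delta(D,2^t) \geq 1-\epsilon$ whenever $0
\leq t \leq t_\nu-c_\epsilon$.
\end{enumerate} \end{theorem}

Since $x \geq 1+\log x$, one has $m-1-\log(n_1/n_m) \leq R \leq
m-1$. Hence $t_\nu=\log_2 n+\frac12\log_2 m+O(1)$ if $n_1/n_m$ is
bounded, or if $m \geq 2\log n$. In all cases the error is $O(\log\log
n)$.

For the second result, let $N_{uv}$ be the number of $i$ with $d_i=u$
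and $d_{i+1}=v$. Define
\[ W_{uv}=N_{uv}-N_{vu}, \qquad
\Theta=\sum_{u<v}\frac{W_{uv}^2}{n_un_v}, \qquad
\sigma^2=\frac{\lambda^2\Theta}{12}. \]
We will often use the inequalities
\begin{equation} \label{rows}
|W_{uv}| \leq n_v, \qquad \sum_u |W_{uv}| \leq 2n_v.
\end{equation}
As $n_u \geq n_{v-1}$ for $u<v$, they imply that $\Theta \leq 2R$.

\begin{theorem} \label{profile} Along any sequence of decks and
integers $a$ with $a/(nm^{1/4}) \rightarrow \infty$,
\[ \Delta(D,a)=2\Phi(\sigma/2)-1+o(1). \] \end{theorem}

The hypothesis on $a$ cannot be weakened; see the remark after Lemma
\ref{pairs}. For distinct cards $\Theta=n-1$, and one recovers
(\ref{bd}).

\begin{cor} \label{three} Suppose that each kind occurs $n/m$
times. If $a/\theta \rightarrow c \in (0,\infty)$, then $\Delta(D,a)$
tends to the quantity (\ref{bd}) in each of the following cases.
\begin{enumerate}
\item $D$ is the worst deck, or $D$ is $12\cdots m\,12 \cdots m\cdots$;
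here $m \rightarrow \infty$ and $\theta=nm^{1/2}$.
\item $D$ is uniformly random, $m/n^{2/3} \rightarrow \infty$ and
$\theta=n^{1/2}m$. The convergence is in probability.
\item $D$ is sorted, $m/n^{4/5} \rightarrow \infty$ and
$\theta=m^{3/2}$.
\end{enumerate} \end{cor}

\begin{proof} In each case $\theta/(nm^{1/4}) \rightarrow \infty$, so
it is enough to compute $\Theta$. Every deck has $\Theta \leq
\sum_{u,v}N_{uv}^2/(n_un_v) \leq m$, and the periodic deck has $\Theta
\geq m-1$ when $m \geq 3$. The sorted deck has
$\Theta=(m-1)m^2/n^2$. In a random deck the expected number of $i$ with
$d_i=d_{i+1}$ is $O(n/m)$. The expected number of $i \neq j$ with
$\{d_i,d_{i+1}\}=\{d_j,d_{j+1}\}$ is $O(n/m+n^2/m^2)$. Both are $o(n)$,
so $\sum_{u<v}W_{uv}^2 \sim n$ and $\Theta \sim m^2/n$ in
probability. \end{proof}

\section{A Walk on the Circle} \label{circle}

We use the dynamical description of shuffling from \cite{BD}. Let
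$U_1<\cdots<U_n$ be the order statistics of $n$ independent uniform
points of $[0,1]$. Give the $i$th card the {\it time} $T_i=\{aU_i\}$,
where braces denote the fractional part. Sorting the cards by their
times performs an $a$-shuffle. Sorting by independent uniform times
gives a uniformly random deck.

Let $f$ be the density of $(T_1,\cdots,T_n)$, and let $r$ be the number
of $i$ with $T_i>T_{i+1}$. The integer parts of the $aU_i$ form a
weakly increasing sequence in $\{0,\cdots,a-1\}$ which increases
strictly at these $r$ places. Therefore
\[ f=\frac{n!}{a^n}\binom{n+a-1-r}{n}=a^{-n}\prod_{i=0}^{n-1}(a-r+i) \]
if $r<a$, and $f=0$ otherwise.

Norms will refer to Lebesgue measure on $[0,1]^n$. Let $\Pi$ be the
orthogonal projection which averages a function over the permutations
of coordinates that preserve kinds. Since $f$ depends only on the
relative order of the times, $\Pi f$ is the likelihood ratio of the
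shuffled deck. Thus $\Delta(D,a)=\frac12\|\Pi f-1\|_1$. In particular,
an event which is invariant under these permutations gives a lower
bound for $\Delta(D,a)$.

Put $\rho=\lambda/(1-e^{-\lambda})$ and $p(x)=\rho e^{-\lambda\{x\}}$.
This is the density of an exponential variable of rate $\lambda$,
reduced mod 1. The stationary random walk on the circle with step
density $p$ has joint density
\[ g=\prod_{i=1}^{n-1}p(T_{i+1}-T_i)=\rho^{n-1}e^{-\lambda(r+T_n-T_1)}.\]

\begin{lemma} \label{dominate} One has $f \leq e^{2\lambda}g$
everywhere. Consequently
\[ \left|\Delta(D,a)-\tfrac12\|\Pi g-1\|_1\right| \leq 2\lambda. \]
\end{lemma}

\begin{proof} We may assume that $y=a-r$ is positive. Then
$\sum_{i=0}^{n-1}\log(y+i) \leq \int_y^{y+n}\log x\,dx$. The concave
function $y \mapsto \int_y^{y+n}\log x\,dx-\lambda y$ is largest at
$y=n/(e^\lambda-1)$, where its value is
$n\log(n/(1-e^{-\lambda}))-n$. Since $\lambda a=n$, this gives $f \leq
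\rho^ne^{-\lambda r} \leq \rho e^\lambda g$. Finally $\rho \leq
e^\lambda$. It follows that $\frac12\|f-g\|_1 \leq 1-e^{-2\lambda} \leq
2\lambda$, and $\Pi$ is a contraction of $L^1$. \end{proof}

\section{Clusters} \label{clusters}

Write $e(x)=\exp(2\pi\ii x)$ and $b(x)=\frac12-\{x\}$. The function $b$
is odd almost everywhere, and $\|b\|_2^2=1/12$. For $j \neq 0$ the
Fourier coefficients of $p$ and $b$ are $\hat
p(j)=\lambda/(\lambda+2\pi\ii j)$ and $\hat b(j)=1/(2\pi\ii j)$. Hence
\begin{equation} \label{fourier}
\|p-1\|_2 \leq \lambda, \qquad \|p-1-\lambda b\|_2 \leq \lambda^2.
\end{equation}

We now break $g$ into {\it pieces}. Each piece has a {\it support} $S
\subseteq \{1,\cdots,n\}$, an {\it interval} $[\min S,\max S]$, an {\it
order}, and a function. There are three sorts.
\begin{enumerate}
\item For each $i<n$ there is a {\it link}, with support $\{i,i+1\}$,
order 1 and function $\lambda b(T_{i+1}-T_i)$.
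\item For each $i<n$ there is a {\it remainder}, with support
$\{i,i+1\}$, order 2 and function $(p-1-\lambda b)(T_{i+1}-T_i)$.
\item For each $S$ with $\max S-\min S \geq 2$ there is one piece with
support $S$ and order $\max S-\min S$. Its function is defined in the
next proof.
\end{enumerate}
A {\it configuration} $\Gamma$ is a set of pieces with disjoint
intervals, and $\varphi_\Gamma$ is the product of their functions.

\begin{lemma} \label{expand} One has $g=\sum_\Gamma
\varphi_\Gamma$. The function of a piece of order $o$ depends only on
the times in its support, integrates to zero in each of them, and has
$L^2$ norm at most $\lambda^o$. \end{lemma}

\begin{proof} With $j_0=j_n=0$, the Fourier expansion of $g$ is
\[ g=\sum_{j_1,\cdots,j_{n-1}} \ \prod_{i=1}^{n-1}\hat p(j_i)
\prod_{i=1}^n e\big((j_{i-1}-j_i)T_i\big). \]
A maximal run $j_s,\cdots,j_{t-1}$ of nonzero frequencies determines
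the set $S=\{i \in [s,t]: j_{i-1} \neq j_i\}$, which contains $s$ and
$t$. Different runs have disjoint intervals $[s,t]$, and each term of
the sum is a product of one factor for each run. Let $\varphi_S$ be the
sum of these factors over all runs which determine $S$. Every term of
$\varphi_S$ has nonzero frequency in $T_i$ exactly when $i \in
S$. Different runs give different characters, so $\|\varphi_S\|_2 \leq
\|p-1\|_2^{t-s}$. If $t-s \geq 2$, take $\varphi_S$ as the function of
the piece. If $S=\{i,i+1\}$, then $\varphi_S=p(T_{i+1}-T_i)-1$ is the
sum of a link and a remainder. The bounds follow from
(\ref{fourier}). \end{proof}

Many links cancel when $\Pi$ is applied. For each $u<v$, pair off
$\min(N_{uv},N_{vu})$ of the links reading $uv$ with links reading
$vu$, in some fixed way. Call these links {\it paired}. The remaining
$|W_{uv}|$ links between the kinds $u$ and $v$ are called {\it
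free}. The {\it shadow} of a paired link is the union of its support
and that of its partner. The shadow of any other piece is its
interval. A paired link of $\Gamma$ is {\it isolated} if its shadow
meets the shadow of no other piece of $\Gamma$. Call $\Gamma$ {\it
reduced} if it contains no link between two cards of the same kind and
no isolated paired link.

\begin{lemma} \label{cancel} One has $\Pi g=\sum_{\Gamma \ {\rm
reduced}} \Pi\varphi_\Gamma$. \end{lemma}

\begin{proof} If $\Gamma$ contains a link between two cards of the same
kind, then interchanging those cards changes the sign of
$\varphi_\Gamma$. So $\Pi\varphi_\Gamma=0$.

Consider any other $\Gamma$ which is not reduced. Take the isolated
paired link whose shadow has the smallest minimum, and replace it by
its partner. The result $\Gamma^*$ is a configuration with the same
shadows, so $\Gamma \mapsto \Gamma^*$ is an involution. Some kind
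preserving permutation of the shadow carries the support of the link to
that of its partner. It fixes the supports of the other pieces. The two
links read in opposite directions and $b$ is odd, so
$\Pi\varphi_{\Gamma^*}=-\Pi\varphi_\Gamma$. \end{proof}

In a reduced configuration, join two pieces if their shadows meet. The
connected classes are called {\it clusters}. The support of a cluster
is the union of the supports of its pieces, and its order is the sum of
their orders. Any subset of the clusters of a reduced configuration
forms a reduced configuration.

\begin{lemma} \label{count} The clusters of order 1 are the free
links. A cluster of order $o$ has support of size between $2$ and
$2o$. There is an absolute constant $K$ such that at most $K^o$
clusters of order $o$ contain a given position in their
support. \end{lemma}

\begin{proof} The first two assertions follow from the definitions. Make
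a graph on $\{1,\cdots,n\}$ by joining $i$ to $i+1$, and by joining the
first positions of partner links. All degrees are at most 3. The union
of the shadows in a cluster is a connected set of size $j \leq 4o$. By
traversing a spanning tree, one sees that at most $9^j$ connected sets
of size $j$ contain a given position. Given the set, mark each of its
positions as lying outside the support, as the first position of a
link, as the first position of another piece, or as a later position of
a piece. The intervals are disjoint, so these marks determine the
cluster. There are at most $4^j$ markings. \end{proof}

Fix an absolute constant $\lambda_0 \in (0,1)$ with $\sum_{o \geq
1}(16K\lambda_0)^o \leq 1$. Write $|X|$ for the size of the support of
a cluster $X$, and $o(X)$ for its order. For every position $i$, Lemma
\ref{count} gives
\begin{equation} \label{small}
\sum_{X \ni i} 4^{|X|}\lambda_0^{o(X)} \leq 1.
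\end{equation}

\section{Upper Bounds} \label{upper}

A {\it diagram} is a triple $(\Gamma,\Gamma',\beta)$. Here $\Gamma$ and
$\Gamma'$ are reduced configurations, and $\beta$ is a kind preserving
bijection from the support $S$ of $\Gamma$ to the support of
$\Gamma'$. The order $o$ of the diagram is the sum of the orders of all
the clusters on both sides, and its {\it weight} is
\[ \lambda^o \prod_{i \in S}\frac{3}{n_{d_i}}. \]

\begin{lemma} \label{glue} Let $\mathcal G$ be a set of reduced
configurations. Then $\|\sum_{\Gamma \in \mathcal
G}\Pi\varphi_\Gamma\|_2^2$ is at most the total weight of the diagrams
with $\Gamma,\Gamma' \in \mathcal G$. \end{lemma}

\begin{proof} The inner product of $\Pi\varphi_\Gamma$ and
$\Pi\varphi_{\Gamma'}$ is the average, over kind preserving
permutations $\pi$, of the inner product of $\varphi_\Gamma$ permuted
by $\pi$ with $\varphi_{\Gamma'}$. By Lemma \ref{expand} this vanishes
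unless $\pi$ carries one support onto the other, and its absolute value
is at most $\lambda^o$. Suppose that $S$ contains $s_u$ cards of kind
$u$. The chance that $\pi$ restricts to a given $\beta$ is $\prod_u
(n_u-s_u)!/n_u!$. Each factor is at most $(n_u!)^{-s_u/n_u} \leq
(3/n_u)^{s_u}$. \end{proof}

A diagram has an associated bipartite multigraph. The vertices are the
clusters of $\Gamma$ and those of $\Gamma'$. Each $i \in S$ gives an
edge from the cluster containing $i$ to the cluster containing
$\beta(i)$. The components are nonempty connected diagrams. They
determine the diagram, and the weight is multiplicative over
them. Hence the total weight of all diagrams is at most the exponential
of the total weight of the connected ones.

\begin{lemma} \label{explore} When $\lambda=\lambda_0$, the connected
diagrams have total weight at most $3m$. \end{lemma}

\begin{proof} Every vertex has degree at least 2, so some edge $i$ lies
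on a cycle. This edge contributes a factor $3/n_{d_i}$ to the weight,
and $\sum_i 3/n_{d_i}=3m$. So fix $i$, and consider the connected
diagrams in which the edge $i$ lies on a cycle. It is enough to show
that their weights, with this factor omitted, sum to at most 1.

We build a diagram by a random procedure. To {\it open} a position on
one of the two sides means to choose a cluster $X$ containing it, with
probability $4^{|X|}\lambda_0^{o(X)}$, and to add $X$ to that side. This
is legitimate by (\ref{small}). The procedure fails with the remaining
probability, and also fails whenever its choices are inconsistent.

Begin by opening $i$ on the first side. Then repeatedly take the first
position, in some fixed order, which lies in a chosen cluster, has not
yet been matched, and is not the starting position. Let $u$ be its
kind. With probability $1/4$, declare it to be $\beta(i)$. Otherwise
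match it with a uniformly chosen position of kind $u$ on the other
side, and open that position if it is not already in a chosen cluster.
Each such match has probability $3/(4n_u)$. Stop when no position is
left to take.

The diagrams under consideration stay connected when the edge $i$ is
deleted, so each of them can be produced in this way. The number of
steps is at most $\sum |X|$, the sum being over the clusters on both
sides. The factors $4^{|X|}$ therefore make up for the factor $1/4$ at
each step. Thus the chance of producing a diagram is at least its
weight with the factor $3/n_{d_i}$ omitted. These chances sum to at
most 1. \end{proof}

Call a connected diagram {\it simple} if each side is a single free
link.

\begin{lemma} \label{weights} Let $\lambda \leq \lambda_0$. The simple
diagrams have total weight $9\lambda^2\Theta$. The other connected
diagrams have total weight at most
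\[ \eta=72\lambda^3\sqrt{\Theta m}+3m(\lambda/\lambda_0)^4. \]
\end{lemma}

\begin{proof} The diagrams of order 2 are the simple ones. There are
$W_{uv}^2$ of them on the kinds $u<v$, each of weight
$9\lambda^2/(n_un_v)$.

In a diagram of order 3, one side is a free link. The other side is a
piece of order 2 on two positions with the same two kinds. Let
$N'_{uv}$ count the pairs of positions at distance 1 or 2 whose kinds
are $u$ and $v$. Then $N'_{uv} \leq 4n_u$ and $\sum_u N'_{uv} \leq
4n_v$, so $\sum_{u<v}(N'_{uv})^2/(n_un_v) \leq 16m$. By the
Cauchy-Schwarz inequality, these diagrams have total weight at most
\[ 18\lambda^3\sum_{u<v}\frac{|W_{uv}|N'_{uv}}{n_un_v} \leq
72\lambda^3\sqrt{\Theta m}. \]

The weight of a diagram of order at least 4 is at most
$(\lambda/\lambda_0)^4$ times its weight at $\lambda_0$. Now apply
Lemma \ref{explore}. \end{proof}

We obtain a bound for each individual deck. Since $\Theta \leq 2R$ and
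$M \geq 1$, it implies part 1 of Theorem \ref{cutoff}.

\begin{prop} \label{each} For every deck and every $a$,
\[ \Delta(D,a) \leq C\left(\lambda+\lambda\sqrt\Theta+\lambda^2\sqrt
m\right). \] \end{prop}

\begin{proof} By increasing $C$, we may assume that $\lambda \leq
\lambda_0$ and that $\lambda^2\Theta$ and $\lambda^4m$ are at most
1. Lemmas \ref{cancel}, \ref{glue} and \ref{weights} give
\begin{equation} \label{second}
\|\Pi g\|_2^2 \leq \exp(9\lambda^2\Theta+\eta) \leq
\exp\left(C(\lambda^2\Theta+\lambda^4m)\right).
\end{equation}
Now $\|\Pi g-1\|_1^2 \leq \|\Pi g\|_2^2-1$, and the result follows from
Lemma \ref{dominate}. \end{proof}

{\bf Remark:} Let $\hat Q_a(\mu)$ be the Fourier transform of the
$a$-shuffle at the unitary irreducible representation $\mu$ of
$S_n$. The average of $\|\Pi f\|_2^2$ over all decks is the squared
Hilbert-Schmidt norm of the transition matrix. So for $\lambda \leq
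\lambda_0$, Young's rule, Lemma \ref{dominate} and (\ref{second}) give
\[ \sum_\mu K_{\mu\nu}\|\hat Q_a(\mu)\|_{HS}^2 \leq
\exp\left(4\lambda+C(\lambda^2R+\lambda^4m)\right), \]
where the $K_{\mu\nu}$ are Kostka numbers. The trivial representation
contributes 1 to the sum.

\section{The Limit Profile} \label{limit}

This section proves Theorem \ref{profile}. The hypothesis says that
$\lambda^4m \rightarrow 0$, so in particular $\lambda \rightarrow
0$. After passing to a subsequence, $\sigma$ has a limit $\sigma_0 \in
[0,\infty]$. Until the last paragraph of the section we assume that
$\sigma_0$ is finite. Then $\eta \rightarrow 0$, and the total weight
of all diagrams stays bounded. Expectations are taken with respect to
independent uniform times.

For $u<v$ put
\[ Y_{uv}=\frac{\lambda W_{uv}}{n_un_v}\sum_{d_i=u,\ d_j=v}b(T_j-T_i),
\qquad \sigma_{uv}^2=E\,Y_{uv}^2=\frac{\lambda^2W_{uv}^2}{12n_un_v}. \]
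Let $Y=\sum_{u<v}Y_{uv}$. Regard $\{u,v\}$ as an edge of the complete
graph on the kinds. Let $G_j$ be the sum of the products $Y_{e_1}\cdots
Y_{e_j}$ over all sets of $j$ disjoint edges, with $G_0=1$.

\begin{lemma} \label{clean} One has $\|\Pi g-\sum_j G_j\|_2
\rightarrow 0$. Moreover $2^j\|G_j\|_2$ is bounded, uniformly in $j$,
along the sequence. \end{lemma}

\begin{proof} Call a configuration {\it clean} if it consists of free
links and no kind occurs twice in its support. Applying $\Pi$ to the
sum of the free links between $u$ and $v$ gives $Y_{uv}$, and $\Pi$
averages over different kinds independently. So $G_j$ is the sum of
$\Pi\varphi_\Gamma$ over clean configurations with $j$ links.

If $\Gamma$ is reduced but not clean, then every diagram
$(\Gamma,\Gamma',\beta)$ has either a component which is not simple, or
two simple components which share a kind. Let $w_u$ be the total weight
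of the simple diagrams involving the kind $u$. Then $w_u \leq
18\lambda^2$ by (\ref{rows}), and $\sum_u w_u=18\lambda^2\Theta$. By
Lemma \ref{glue},
\[ \Big\|\Pi g-\sum_j G_j\Big\|_2^2 \leq \Big(\eta+\sum_u
w_u^2\Big)\exp(9\lambda^2\Theta+\eta) \rightarrow 0. \]

The diagrams which bound $\|G_j\|_2^2$ have order $2j$. Replacing
$\lambda$ by $2\lambda$ in the weights multiplies each of their weights
by $4^j$. By Lemma \ref{weights}, the total weight of all diagrams is
still bounded after this replacement. \end{proof}

Let $Z$ be normal with mean 0 and variance $\sigma_0^2$. Define the
Hermite polynomials $H_j$ by $\sum_j
H_j(z)t^j=\exp(tz-t^2\sigma_0^2/2)$.

\begin{lemma} \label{moments} The variable $Y$ converges in
distribution to $Z$. For each fixed $j$, $\|G_j-H_j(Y)\|_2 \rightarrow
0$. \end{lemma}

\begin{proof} Let $\Sigma$ be the symmetric matrix with entries
$\sigma_{uv} \geq 0$ and zero diagonal. Its squared Hilbert-Schmidt norm
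is $2\sigma^2$. By (\ref{rows}), $\sum_v \sigma_{uv}\sqrt{n_v} \leq
\lambda\sqrt{n_u}$. So by Schur's test its operator norm is at most
$\lambda$. In particular $r_u^2=\sum_v\sigma_{uv}^2$ is at most
$\lambda^2$.

Consider $E(Y_{e_1}\cdots Y_{e_k})$ for fixed $k$, and view the $e_i$
as the edges of a multigraph. Each $Y_{uv}$ has conditional mean zero
given the times of either one of its kinds. So the expectation vanishes
if some vertex has degree one. It factors over connected components.
For each fixed $q \geq 2$, the Marcinkiewicz-Zygmund inequality,
applied first to the sum over $j$ and then to the sum over $i$, gives
$\|Y_{uv}\|_q=O(\sigma_{uv})$. Thus the expectation is
$O(\prod\sigma_{e_i})$.

Fix the shape of a connected multigraph with $k$ edges and all degrees
at least 2, and sum $\prod\sigma_{e_i}$ over all assignments of kinds
to its vertices. We claim that the sum tends to zero unless the shape
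is a double edge. For a cycle of length $k \geq 3$ the sum is at most
${\rm tr}\,\Sigma^k \leq 2\sigma^2\lambda^{k-2}$. Any other shape has a
vertex of degree $\delta \geq 3$. Fix the kind $u$ of that vertex. Each
remaining index occurs in at least two factors, so repeated use of the
Cauchy-Schwarz inequality bounds the sum over them by
$r_u^\delta(2\sigma^2)^{(k-\delta)/2}$. Since $\sum_u r_u^\delta \leq
2\sigma^2\lambda^{\delta-2}$, the claim follows.

Now expand $E(Y^kG_j)$ and $E(G_j^2)$. In the limit, only the terms in
which the factors pair off into disjoint double edges contribute. As
$\max r_u \rightarrow 0$, each pairing contributes a factor
$\sigma_0^2$ per pair. Two factors from the same $G_j$ cannot be paired
with each other. These are the rules for computing Gaussian moments,
and they give
\[ E(Y^kG_j) \rightarrow E\left(Z^kH_j(Z)\right), \qquad E(G_j^2)
\rightarrow \frac{\sigma_0^{2j}}{j!}=E\left(H_j(Z)^2\right). \]
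The case $j=0$ proves the first assertion, by the method of
moments. Expanding $E(G_j-H_j(Y))^2$ proves the second. \end{proof}

By Lemmas \ref{clean} and \ref{moments}, $\Pi g$ converges in
distribution to $\sum_j H_j(Z)=\exp(Z-\sigma_0^2/2)$. It is bounded in
$L^2$ by (\ref{second}). Therefore
\[ \tfrac12\|\Pi g-1\|_1 \rightarrow \tfrac12E\left|e^{Z-\sigma_0^2/2}
-1\right|=2\Phi(\sigma_0/2)-1, \]
and Lemma \ref{dominate} gives the same limit for $\Delta(D,a)$.

Finally suppose that $\sigma_0=\infty$. Fix $L>0$, and double $a$ until
$\sigma$ lies in $[L,2L]$. The hypothesis of the theorem still
holds. By (\ref{mono}) and the case just treated, the original sequence
has $\liminf\Delta(D,a) \geq 2\Phi(L/2)-1$. Letting $L \rightarrow
\infty$ completes the proof of Theorem \ref{profile}.

\section{Lower Bounds} \label{lower}

Theorem \ref{profile} will account for the term $R$ in the definition
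of $M$. Two other constructions are needed, one for the term $\sqrt m$
and one for bounded $M$. Put $\phi=\lambda/(\lambda-2\pi\ii)$. Under
the density $g$, the mean of $e(T_j-T_i)$ is $\phi^{j-i}$ for $j \geq
i$.

\begin{lemma} \label{pairs} Suppose that $\lambda$ is less than a
suitable absolute constant, and that $n_{2k} \geq 2$ for some $k \geq
1$. Then some deck has $\Delta(D,a) \geq 1-C/(k\lambda^4)$. \end{lemma}

\begin{proof} For $v=2,4,\cdots,2k$, form a segment by repeating the
two letter word $(v,v-1)$ exactly $n_v$ times. Begin the deck with
these segments, and put the remaining cards after them. Let
\[ Z_v=1-\frac{1}{n_v}\Big|\sum_{d_i=v}e(T_i)\Big|^2. \]
For uniform times the $Z_v$ are independent with mean zero. They are
also independent under $g$, since $Z_v$ depends only on the steps
inside its segment. As $\phi^2=-\lambda^2/(4\pi^2)+O(\lambda^3)$, the
mean of $Z_v$ under $g$ is
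\[ -\frac{2}{n_v}\sum_{j=1}^{n_v-1}(n_v-j)\,{\rm Re}\,\phi^{2j} \geq
c\lambda^2. \]
In the expansion of $|\sum_{d_i=v}e(T_i)|^4$, a term with indices $i_1
\leq i_2 \leq i_3 \leq i_4$ has mean of absolute value at most
$|\phi|^{i_2-i_1+i_4-i_3}$. Hence $Z_v$ has variance at most $C$. The
same holds for uniform times, with $\phi$ replaced by 0.

By Chebyshev's inequality, the event $\sum_v Z_v>ck\lambda^2/2$ has
probability at most $C/(k\lambda^4)$ for uniform times. Its complement
has probability at most $C/(k\lambda^4)$ under $g$, and so also under
$f$, by Lemma \ref{dominate}. \end{proof}

{\bf Remark:} Suppose that the multiplicities are equal, $m=2k
\rightarrow \infty$ and $m \leq n^{2/3}$. This deck then has $\Theta
\leq m^3/n^2 \leq 1$. If $a$ is a small constant multiple of
$nm^{1/4}$, then $\sigma \rightarrow 0$ although $\Delta(D,a)$ stays
close to 1. So the hypothesis of Theorem \ref{profile} is sharp.

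The next proof uses the following case of Dobrushin's central limit
theorem (Theorem 1.1 of \cite{SV}). Consider a sequence of Markov
chains on the circle whose transition densities are bounded below by a
fixed positive constant. Form sums of uniformly bounded functions of
the successive states. If the sum of the variances of the terms tends
to infinity, then the standardized sums are asymptotically normal.

\begin{lemma} \label{few} For each $\epsilon>0$ there is a number
$\Lambda$ with the following property. If $a$ is a power of 2 and
$\lambda \geq \Lambda$, then for any multiplicities some deck has
$\Delta(D,a) \geq 1-\epsilon$. \end{lemma}

\begin{proof} Call the cards of kind $m$ {\it marked}. Their number
$k=n_m$ is at most $n/2$. We first treat large $k$. Fix a large number
$\Lambda_1$, suppose that $\lambda \in [\Lambda_1,2\Lambda_1]$, and let
$k \rightarrow \infty$. Error terms may depend on $\Lambda_1$.

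Let $P=\lceil\lambda\rceil$, and let $\chi$ be the indicator function
of the residues $1,\cdots,\lfloor P/2\rfloor$ mod $P$. Among the first
$k$ positions, put marked cards exactly where $\chi=1$. Put the
remaining $s$ marked cards at the bottom of the deck. Let $B_1$ and
$B_2$ be the sums of $e(T_i)$ over these two groups. For uniform times
$E|B_1+B_2|^2=k$. So the event
\[ |B_1+B_2| \leq \sqrt{\lambda k} \]
has probability at least $1-1/\lambda$. We show that it is unlikely
after a shuffle.

Suppose that $s \geq 1$. Given $U_{n-s}$, the last $s$ points form an
independent uniform sample from $(U_{n-s},1)$. For such a point $U$,
the mean of $e(aU)$ has absolute value at most
$1/(a(1-U_{n-s}))$. Since $E(1/(1-U_{n-s}))=n/s$, it follows that
$E|B_2| \leq \sqrt k+\lambda$. Thus $|B_2|>\sqrt{\lambda k}$ has
probability at most $\lambda^{-1/2}+o(1)$.

Next compare $(U_1,\cdots,U_k)$ with the first $k$ points of a Poisson
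process of rate $n$. The ratio of the densities is
\[ \frac{n!}{(n-k)!\,n^k}(1-U_k)^{n-k}e^{nU_k}. \]
This is largest at $U_k=k/n$, where it is at most 2 by Stirling's
formula, because $k \leq n/2$. For the Poisson process the times form
the walk with step density $p$, started at 0. Since $|B_1|$ is
invariant under rotations, we may replace this walk by the stationary
one.

Let $\hat\chi(j)=P^{-1}\sum_{i=1}^P\chi(i)e(ij/P)$. Summing the
covariances of the stationary walk gives
\[ E|B_1|^2=k\sum_{j=0}^{P-1}|\hat\chi(j)|^2\,
\frac{1-|\phi|^2}{|1-\phi\,e(-j/P)|^2}+O(1). \]
All the terms are nonnegative. Moreover $|\hat\chi(1)| \geq c$,
$1-|\phi|^2 \geq c\lambda^{-2}$, and $|1-\phi\,e(-1/P)| \leq
C\lambda^{-2}$. Hence $E|B_1|^2 \geq c\lambda^2k$ for large $k$. By
rotation invariance, ${\rm Re}\,B_1$ has mean zero and variance
$\frac12E|B_1|^2$. Dobrushin's theorem now shows that $|B_1| \leq
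2\sqrt{\lambda k}$ has probability at most $C\lambda^{-1/2}+o(1)$.

Altogether $\Delta(D,a) \geq 1-C\lambda^{-1/2}-o(1)$. So one can choose
$\Lambda_1$ and then $k_1$ in such a way that the lemma holds for $k
\geq k_1$ and $\lambda \in [\Lambda_1,2\Lambda_1]$. By (\ref{mono}) it
holds for $k \geq k_1$ and all $\lambda \geq \Lambda_1$.

If $k<k_1$, put a marked card on top. After a shuffle, its time is less
than $\lambda^{-1/2}$ with probability at least
$1-e^{-\sqrt\lambda}$. For uniform times, the chance that some marked
card has such a small time is at most $k_1\lambda^{-1/2}$. This proves
the lemma for a suitable $\Lambda \geq \Lambda_1$. \end{proof}

We now prove part 2 of Theorem \ref{cutoff}.

\begin{proof} If the assertion fails, then there are $\epsilon>0$ and a
sequence of pairs $(\nu,a)$, with $a$ a power of 2, along which
$\lambda\sqrt M \rightarrow \infty$ and $\max_D\Delta(D,a)<1-\epsilon$.
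By (\ref{mono}) the last inequality persists when $a$ is doubled. So we
may make $\lambda\sqrt M$ tend to infinity as slowly as we wish. After
passing to a subsequence, one of three cases occurs.

{\it Case 1: $M$ is bounded.} Then $\lambda \rightarrow \infty$, which
contradicts Lemma \ref{few}.

{\it Case 2: $R/\sqrt m \rightarrow \infty$.} Then $M \sim R$, and we
may assume that $\lambda^4m \rightarrow 0$ and $\lambda^2R \rightarrow
\infty$. For some residue class mod 3, the sum of $n_v/n_{v-1}$ over
the $v \geq 3$ in that class is at least $(R-1)/3$. For each such $v$,
form a segment by repeating $(v-1,v,v-2)$ exactly $n_v$ times. These
segments use disjoint sets of kinds. Begin the deck with them. Then
$W_{v-1,v}=n_v$ for each such $v$, so $\Theta \geq (R-1)/3$. Thus
$\sigma \rightarrow \infty$, and $\Delta(D,a) \rightarrow 1$ by Theorem
\ref{profile}.

{\it Case 3: $M \rightarrow \infty$ and $R/\sqrt m$ is bounded.} Then
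$m \rightarrow \infty$, and we may assume that $\lambda \rightarrow 0$
and $\lambda^4m \rightarrow \infty$. At most $R+1=o(m)$ kinds have
multiplicity one. So Lemma \ref{pairs} applies with $k=\lfloor
m/4\rfloor$, and gives a deck with $\Delta(D,a) \rightarrow 1$.

Each case leads to a contradiction. \end{proof}

\section{Other Starting Orders} \label{other}

For fixed $m$, Theorem \ref{cutoff} says that the worst deck needs
$\log_2 n+O(1)$ shuffles. This is also the number found in \cite{ADS}
for the separation distance of a sorted deck. In total variation,
however, half as many suffice for the sorted deck.

\begin{prop} \label{sorted} Let $D$ be the sorted deck with $\ell=n/m
\geq 2$ cards of each kind. Then $\Delta(D,a) \leq C_m\sqrt n/a$, where
$C_m$ depends only on $m$. \end{prop}

\begin{proof} Put $V_0=0$, $V_m=1$ and $V_u=U_{u\ell}$ for $0<u<m$. Given
these points, the other points of kind $u$ form an independent uniform
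sample from an interval of length $L_u=V_u-V_{u-1}$. Their times have a
density which is within $1/(aL_u)$ of 1. By Pinsker's inequality,
replacing them by uniform times costs at most $\sqrt\ell/(aL_u)$ in
total variation. The length $L_u$ has a beta distribution, with
$E(1/L_u) \leq 2m$.

The times $\{aV_u\}$, $0<u<m$, remain. Given $V_1,\cdots,V_{u-1}$, the
variable $aV_u$ has a scaled beta density. This density is unimodal,
with maximum at most $C_m\sqrt n/(a(1-V_{u-1}))$. Reducing a unimodal
density mod 1 gives a density which differs from 1 by at most twice the
maximum. Taking expectations and summing over $u$ completes the
proof. \end{proof}

The expansion used in this paper requires $n/a$ to be small. It
therefore does not give the mixing time of a general starting order
with few kinds of card, or the shape of the cutoff in that case. We
close with three problems.

{\it Problem 1:} Fix $m$ and take equal multiplicities. Does a typical
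deck mix in $(\frac12+o(1))\log_2 n$ shuffles? The second moment method
leads to the cycle structure of a shuffle followed by an independent
inverse shuffle. One would like an analog for this product of the
theorem of Diaconis, McGrath and Pitman \cite{DMP}.

{\it Problem 2:} For fixed $m$ and $a \sim cn$, find the limit of
$\max_D\Delta(D,a)$ and the decks which attain it.

{\it Problem 3:} Inverse shuffles of a deck with repeated cards
describe the dealing of distinct cards into hands \cite{CH}. How many
shuffles are needed when a fixed number of players are dealt cards in
rotation?

\end{document}
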